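\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Positive measures, Wronskians, and the lower tail\\ of the Log Gamma polymer}
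\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cafasso and Claeys expressed the Laplace transform of the Log Gamma polymer partition function, in a restricted range of parameters, as an average multiplicative statistic of a signed biorthogonal measure. We prove such an identity for all parameters, with an explicit Poisson process in place of the signed measure. In particular, the partition function is infinitely divisible. We then use positivity to determine the lower tail large deviations at quadratic speed, with an explicit rate function, for every temperature, every aspect ratio, and inhomogeneous parameters. For the homogeneous square, the rate function is strictly smaller than the one conjectured by Claeys and Mauersberger, so that their conjecture is false. The proofs rest on a Toda equation for Wronskians of Meijer $G$-functions, which turns out to obey a maximum principle.
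\end{abstract}

\section{Introduction}

We study the law of the partition function of the Log Gamma polymer \cite{Sep,COSZ}. Let $n,N\geq1$, and let $\alpha_1,\dots,\alpha_n$ and $a_1,\dots,a_N$ be real numbers with $\alpha_j>a_k$ for all $j,k$. Take independent weights $d_{j,k}$ such that $1/d_{j,k}$ is Gamma distributed with shape $\alpha_j-a_k$. The partition function and its Laplace transform are
\[
Z=\sum_{\pi:(1,1)\nearrow(n,N)}\ \prod_{(j,k)\in\pi}d_{j,k},\qquad F(t)=\E\big[\e^{-\e^tZ}\big],
\]
where the sum runs over up-right lattice paths. Transposing the lattice replaces $(n,N,\vec\alpha,\vec a)$ by $(N,n,-\vec a,-\vec\alpha)$ and preserves the law of $Z$. So does a common shift of all parameters.

Cafasso and Claeys \cite[Corollary 5.2]{CC} constructed a biorthogonal measure $\mu_N$ on $\R^N$ such that
\begin{equation}\label{eq:CC}
F(t)=\int_{\R^N}\prod_{k=1}^N\big(1-\sigma_t(x_k)\big)\dd\mu_N(\vec x),\qquad \sigma_t(x)=\frac1{1+\e^{-x-t}}.
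\end{equation}
They assume that $n\ge N$, $0\le a_k<\delta_1$ and $\alpha_j>\delta_2$, with $\delta_1<\min\{\delta_2,1-\delta_2\}$. For $n=N$ they also need $\sum_k(\alpha_k+a_k-2\delta_2)<-1$. The measure $\mu_N$ is real, but not necessarily positive. They further expressed $(\log F)'$ through the one-point function of a $t$-dependent deformation of $\mu_N$, and proposed this as a route to large deviations. Fredholm determinant formulas for $F$ can be found in \cite{BCR,BCD,IMS}.

The upper tail of $\log Z$ has linear speed, and its rate function was computed by Georgiou and Sepp\"al\"ainen \cite{GS}. The lower tail is harder. At positive temperature, lower tail rate functions are known for the KPZ equation \cite{Tsai,CC2}, the $q$-deformed polynuclear growth \cite{DLM1,CMR}, and, in variational form, the stochastic six-vertex model \cite{DLM2}. For the Log Gamma polymer, the closest work is that of Claeys and Mauersberger \cite{CM}. For the homogeneous square at small temperature, they computed the asymptotics of \eqref{eq:CC} with $\sigma_t$ replaced by a step function, and they conjectured that the result is the rate function of the polymer. To our knowledge, even the existence of that rate function was open.

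\medskip

Our first result removes both the restrictions and the signs from \eqref{eq:CC}. Given $m\geq2$ and $\vec c\in\R^m$, consider the Meijer $G$-function
\begin{equation}\label{eq:phi}
\phi(t)=G^{m,0}_{0,m}(\e^t\,|\,\vec c)=\frac1{2\pi\ii}\int\e^{-tv}\prod_{j=1}^m\Gamma(v+c_j)\dd v.
\end{equation}
The contour comes from $-\infty$, encircles all poles counterclockwise, and returns to $-\infty$, so that $\phi$ is entire. Writing $\Wr$ for the Wronskian in $t$, we set $\tau_0=1$ and, for $1\le k\le m$,
\begin{equation}\label{eq:tau}
\tau_k(t)=(2\pi\ii)^{-k(k-1)/2}\,\Wr\big(\phi(t_0),\dots,\phi(t_{k-1})\big),\qquad t_l=t+\pi\ii(k-1-2l).
\end{equation}
For the polymer we always take $m=n+N$ and $\vec c=(\vec a,\vec\alpha)$.

\begin{theorem}\label{thm:pos}
Let $n,N\geq1$, and let $\alpha_j>a_k$ be arbitrary.
\begin{enumerate}
\item $F$ extends to an entire function with no zeros in the strip $|\Im t|\le\pi$. With the branch of $\log F$ that is real on $\R$, the function
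\[
\rho(x)=-\frac1\pi\Im\log F(-x+\pi\ii)
\]
is positive and strictly decreasing on $\R$, and $\rho(+\infty)=0$. If $n\geq N$, then
\[
-\rho'(-t)=\frac{\tau_{N-1}(t)\,\tau_{N+1}(t)}{|\tau_N(t+\pi\ii)|^2}.
\]
\item If $\{x_k\}$ is the Poisson process on $\R$ with intensity $\rho(x)\dd x$, then for all $t\in\R$
\begin{equation}\label{eq:poisson}
F(t)=\E\Big[\prod_k\big(1-\sigma_t(x_k)\big)\Big],\qquad \frac{\mathrm d}{\mathrm dt}\log F(t)=\int_\R\sigma_t(x)\rho'(x)\dd x.
\end{equation}
\item We have $\log\E[\e^{-sZ}]=\int_\R\log(1+s\e^x)\rho'(x)\dd x$ for $s\ge0$. Thus $Z$ is a generalized gamma convolution, and in particular it is infinitely divisible.
\end{enumerate}
\end{theorem}

The point process in \eqref{eq:poisson} has infinitely many points and is not a biorthogonal ensemble. In exchange it is a probability measure, and the density $\rho'$ in the logarithmic derivative has a fixed sign and does not depend on $t$. For $N=1$, the variable $Z$ is a product of inverse Gamma variables and part 3 is classical \cite{Bon}. The two other polymers considered in \cite{CC} inherit the result.

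\begin{corollary}\label{cor:OY}
The partition functions of the O'Connell-Yor polymer \cite{OY} and of the mixed polymer \cite{BCFV}, with arbitrary parameters, are generalized gamma convolutions. They satisfy the first identity in \eqref{eq:poisson} for some non-increasing $\rho\ge0$.
\end{corollary}

Our second result concerns the lower tail. We consider a sequence of polymers with $m=n+N\to\infty$, whose parameters may depend on $m$.

\begin{assumption}\label{ass}
The parameters are uniformly bounded, and $\min_j\alpha_j-\max_ka_k$ is bounded away from $0$. The measures $\frac1m\sum_k\delta_{a_k}$ and $\frac1m\sum_j\delta_{\alpha_j}$ converge weakly to non-zero measures $\mu_a$ and $\mu_\alpha$.
\end{assumption}

Then $N/m\to\kappa_0:=\mu_a(\R)\in(0,1)$. For $q\in\R$ and $\nu\geq0$, define
\begin{equation}\label{eq:omega}
\omega(q,\nu)=\frac q2-\frac1{2\pi}\int_0^\infty\Big(\log\frac{q^2+Y^2}{y^2}-\frac{2\pi\nu}{1+y}\Big)\dd y,\qquad Y=y+\pi\nu\coth\pi y,
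\end{equation}
and put
\begin{equation}\label{eq:rate}
\varphi(r)=\sup_{\nu\geq0}\,\inf_{z\in\R}\Big\{\nu r-\int\omega(z-a,\nu)\dd\mu_a(a)-\int\omega(\alpha-z,\nu)\dd\mu_\alpha(\alpha)\Big\},\qquad
\Phi(r)=\int_{-\infty}^r\varphi.
\end{equation}
Let $\psi=\Gamma'/\Gamma$, with $\psi(0)=-\infty$. Let $J=[\max\operatorname{supp}\mu_a,\min\operatorname{supp}\mu_\alpha]$ and
\begin{equation}\label{eq:rc}
r_c=\max_{z\in J}\Big\{\int\psi(z-a)\dd\mu_a(a)+\int\psi(\alpha-z)\dd\mu_\alpha(\alpha)\Big\}.
\end{equation}
In the homogeneous case, $-r_c$ is the limit of $m^{-1}\log Z$ found in \cite{Sep}.

\begin{theorem}\label{thm:ldp}
Under Assumption \ref{ass}, for every $r\in\R$,
\begin{equation}\label{eq:ldp}
\lim_{m\to\infty}\frac1{m^2}\log\PP(\log Z\le-mr)=\lim_{m\to\infty}\frac1{m^2}\log F(mr)=-\Phi(r).
\end{equation}
The function $\Phi$ is finite and convex, it vanishes exactly for $r\le r_c$, and $\Phi(r)=\frac1\pi\e^r\sin\pi\kappa_0+O(r)$ as $r\to+\infty$.
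\end{theorem}

In the setting of \cite{CM}, the formula simplifies.

\begin{corollary}\label{cor:hom}
Let $n=N$, $a_k=0$ and $\alpha_j=2\theta$, with any $\theta>0$. For $r>\psi(\theta)$,
\begin{equation}\label{eq:hom}
\lim_{N\to\infty}\frac1{N^2}\log\PP(\log Z\le-2Nr)=-4\Phi(r)=-4\int_{\psi(\theta)}^r(r-r')\,\nu(r')\dd r',
\end{equation}
where $\nu(r)$ is the unique positive solution of
\begin{equation}\label{eq:nu}
r=\int_0^\infty\Big(\frac1{1+y}-\frac{(y+\pi\nu\coth\pi y)\coth\pi y}{\theta^2+(y+\pi\nu\coth\pi y)^2}\Big)\dd y.
\end{equation}
As $r\downarrow\psi(\theta)$, we have $\Phi(r)\sim(r-\psi(\theta))^3/(6|\psi''(\theta)|)$. The rate function in \cite[Conjecture 1.1]{CM} is strictly larger than $4\Phi(r)$ at every point where it is defined. Hence that conjecture is false.
\end{corollary}

\begin{remark}
The cubic behavior matches the lower tail $\e^{-|x|^3/12}$ of the Tracy-Widom limit in \cite{BCR}. The theorem of \cite{CM} on the step function is not affected by Corollary \ref{cor:hom}. What fails is the ansatz that the step function may replace $\sigma_t$. Heuristically, a particle at distance of order $m$ beyond the step costs only $\e^{-O(m)}$, so that a macroscopic number of particles can cross it.
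\end{remark}

\begin{remark}
We do not prove the analogue of Theorem \ref{thm:ldp} for the O'Connell-Yor and mixed polymers. They correspond to parameters $\alpha_j\to\infty$, and our estimates are not uniform in that limit.
\end{remark}

\begin{remark}
The only input from polymer theory is the integral formula of \cite{COSZ}. Several other ingredients have precedents. Identities between Wronskians of rotated solutions are standard in the ODE/IM correspondence \cite{DDT}, and such Wronskians solve the quantum differential equation of the Grassmannian \cite{GGI}. The angle used in Section \ref{sec:pos} is a complex version of the sign change count for cyclic systems \cite{MPS}. The passage to the limit follows the method of Barles and Souganidis for monotone schemes \cite{BS}. Le Doussal \cite{LD} derived the KPZ lower tail formally from an integrable equation, and the function $Y$ in \eqref{eq:omega} is a variant of a conformal map of Claeys and Wang \cite{CW}.
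\end{remark}

\paragraph{Outline.} Section \ref{sec:wr} collects the properties of $\tau_k$ and identifies $F$ with $\tau_N$. In Section \ref{sec:pos} we locate the zeros of $\tau_k$ and prove Theorem \ref{thm:pos} and Corollary \ref{cor:OY}. Section \ref{sec:max} turns the Toda equation into a nonlocal elliptic equation, whose continuum limit is solved in Section \ref{sec:lim}. Theorem \ref{thm:ldp} is proved in Section \ref{sec:ldp}, and Corollary \ref{cor:hom} in Section \ref{sec:hom}.

\section{Wronskian structure of the Laplace transform}\label{sec:wr}

Throughout this section, $m\ge2$ and $\vec c\in\R^m$. For $0\le j\le m$, put $\phi_j=(c_j-\partial_t)\cdots(c_1-\partial_t)\phi$. By \eqref{eq:phi}, $\phi_j$ is the function $\phi$ with $c_1,\dots,c_j$ increased by $1$, and $\phi_m=\e^t\phi$. Hence all the functions $t\mapsto\phi(t_l)$ in \eqref{eq:tau} solve
\begin{equation}\label{eq:ode}
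(c_m-\partial_t)\cdots(c_1-\partial_t)f=(-1)^{k-1}\e^tf.
\end{equation}
By Abel's formula, $\tau_m$ is a constant multiple of $\e^{t\sum_jc_j}$. Complex conjugation reverses the order of the $t_l$, so that $\overline{\tau_k(\bar t)}=\tau_k(t)$.

\begin{proposition}
For $1\le k\le m-1$,
\begin{equation}\label{eq:toda}
2\pi\ii\,\tau_{k+1}(t)\tau_{k-1}(t)=\tau_k(t+\pi\ii)\tau_k'(t-\pi\ii)-\tau_k'(t+\pi\ii)\tau_k(t-\pi\ii).
\end{equation}
\end{proposition}
\begin{proof}
Apply Jacobi's identity
\[
\Wr(f_0,\dots,f_k)\Wr(f_1,\dots,f_{k-1})=\Wr\big(\Wr(f_0,\dots,f_{k-1}),\Wr(f_1,\dots,f_k)\big)
\]
to $f_l(t)=\phi(t+\pi\ii(k-2l))$.
\end{proof}

We use the classical asymptotics \cite[Section 5.7, Theorem 5]{Luke}: as $\Re t\to+\infty$, uniformly for $|\Im t|\le(m+1)\pi-\delta$ with any $\delta>0$,
\begin{equation}\label{eq:luke}
\phi(t)\sim\frac{(2\pi)^{(m-1)/2}}{\sqrt m}\exp\big(\vartheta t-m\e^{t/m}\big),\qquad\vartheta=\frac1m\Big(\sum_jc_j-\frac{m-1}2\Big).
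\end{equation}
In the same range, it follows that $\phi_j(t)\sim\e^{jt/m}\phi(t)$. We call $\vec c$ \emph{generic} if no two of its entries differ by an integer. We write $\lambda_k$ for the sum of its $k$ smallest entries.

\begin{proposition}\label{prop:asy}
Let $1\le k\le m$. The following hold uniformly for $|\Im t|\le\pi$.
\begin{enumerate}
\item As $\Re t\to+\infty$, for some $C_k>0$,
\begin{equation}\label{eq:plus}
\tau_k(t)\sim C_k\exp\Big(\beta_kt-m\frac{\sin(\pi k/m)}{\sin(\pi/m)}\e^{t/m}\Big),\qquad\beta_k=\frac km\sum_jc_j-\frac{k(m-k)}{2m}.
\end{equation}
\item As $\Re t\to-\infty$, for some $\lambda\in\R$, $\epsilon>0$ and a non-zero polynomial $P$,
\begin{equation}\label{eq:minus}
\tau_k(t)=\e^{\lambda t}\big(P(t)+O(\e^{\epsilon\Re t})\big).
\end{equation}
If $\vec c$ is generic, then $\lambda=\lambda_k$ and $P$ is constant.
\end{enumerate}
\end{proposition}
\begin{proof}
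By row operations, the Wronskian in \eqref{eq:tau} equals $(-1)^{k(k-1)/2}\det(\phi_j(t_l))_{j,l=0}^{k-1}$. Since $|\Im t_l|\le m\pi$, formula \eqref{eq:luke} and the Vandermonde determinant give
\[
\tau_k(t)\sim\e^{k(k-1)t/(2m)}\prod_{l<l'}\frac{\sin(\pi(l'-l)/m)}{\pi}\ \prod_l\phi(t_l).
\]
Now use $\sum_lt_l=kt$ and $\sum_l\e^{t_l/m}=\e^{t/m}\sin(\pi k/m)/\sin(\pi/m)$ to get \eqref{eq:plus}.

In the variable $\e^t$, the only finite singularity of \eqref{eq:ode} is a regular one at $0$, with exponents $c_j$. So its solutions are finite sums of terms $t^p\e^{c_jt}h(\e^t)$ with $h$ entire. Since $\tau_k\not\equiv0$ by \eqref{eq:plus}, we obtain \eqref{eq:minus}.

For generic $\vec c$, summing residues gives $\phi(t)=\sum_jb_j\e^{c_jt}h_j(\e^t)$, with $b_j=\prod_{l\ne j}\Gamma(c_l-c_j)\neq0$ and $h_j(0)=1$. By the Cauchy-Binet formula, $\tau_k$ is a constant multiple of
\[
\sum_{|I|=k}\det\big(b_j\e^{\pi\ii(k-1-2l)c_j}\big)_{j\in I,\,0\le l<k}\ \Wr\big(\e^{c_jt}h_j((-1)^{k-1}\e^t),\ j\in I\big).
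\]
Each determinant is non-zero, because the numbers $\e^{-2\pi\ii c_j}$ are distinct. Each Wronskian is a non-zero constant times $\e^{t\sum_{j\in I}c_j}(1+O(\e^t))$. The smallest exponent, $\lambda_k$, occurs exactly once.
\end{proof}

\begin{proposition}\label{prop:F}
If $n\geq N$ and $\vec c=(\vec a,\vec\alpha)$, then for $t\in\R$
\begin{equation}\label{eq:Ftau}
F(t)=\frac{\e^{-\lambda_Nt}\,\tau_N(t)}{\prod_{j,k}\Gamma(\alpha_j-a_k)},\qquad\lambda_N=\sum_ka_k.
\end{equation}
\end{proposition}
\begin{proof}
A common shift of the parameters changes neither side, so we may assume that they are all positive. Then \cite[Theorem 3.8(ii)]{COSZ}, in the form recalled in \cite[Section 1]{BCR}, states that \eqref{eq:Ftau} holds with $\tau_N(t)$ replaced by
\[
\frac1{(2\pi\ii)^NN!}\int_{(\ii\R)^N}\prod_{i\ne j}\frac1{\Gamma(v_i-v_j)}\ \prod_{i=1}^N\e^{-tv_i}\prod_{j=1}^m\Gamma(v_i+c_j)\dd v_i.
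\]
By the reflection formula,
\[
(2\pi\ii)^{N(N-1)/2}\prod_{i\ne j}\frac1{\Gamma(v_i-v_j)}=\det\big((-v_i)^j\big)_{i,j}\,\det\big(\e^{-\pi\ii(N-1-2l)v_i}\big)_{i,l},
\]
where $0\le j,l<N$ on the right. For $|\Im t|<m\pi/2$, the contour in \eqref{eq:phi} can be deformed to $\ii\R$. As $(N-1)\pi<m\pi/2$, Andr\'eief's identity shows that the integral equals $\tau_N(t)$.
\end{proof}

\section{Zeros and positivity}\label{sec:pos}

\begin{proposition}\label{prop:zeros}
For $0\le k\le m$, the function $\tau_k$ is positive on $\R$ and has no zeros in $|\Im t|\le\pi$. Define
\[
\Theta_k(t)=-\frac1\pi\Im\log\tau_k(t+\pi\ii),\qquad t\in\R,
\]
with the branch of $\log\tau_k$ that is real on $\R$. Then for $1\le k\le m-1$ and $t\in\R$,
\begin{equation}\label{eq:toda2}
\Theta_k'(t)=\frac{\tau_{k+1}(t)\tau_{k-1}(t)}{|\tau_k(t+\pi\ii)|^2}>0.
\end{equation}
\end{proposition}
\begin{proof}
The cases $k=0$ and $k=m$ are clear. Let $1\le k\le m-1$, and suppose that $\tau_k(t_*)=0$ with $0\le\Im t_*<\pi$. Then some combination $f(t)=\sum_l\gamma_l\phi(t_l)\not\equiv0$ has a zero of order $d\geq k$ at $t_*$. Put
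\[
f_j=(c_j-\partial_t)\cdots(c_1-\partial_t)f\quad(0\le j\le m),\qquad w_j=\frac{f_{j+1}}{f_j}\quad(0\le j<m).
\]
By \eqref{eq:ode}, $f_m=\pm\e^tf_0$, so no $f_j$ vanishes identically. Where no $f_j$ vanishes, define the total angle
\[
\mathcal N(t)=\sum_{j=0}^{m-1}|\Arg w_j(t)|,\qquad\Arg\in(-\pi,\pi].
\]

\emph{Monotonicity.} For all but countably many $y$, the line $t=x+\ii y$ contains no zero of any $f_j$. We have $f_j'/f_j=c_{j+1}-w_j$ for $j<m$, and $f_m'/f_m=1+c_1-w_0$. So on such a line $\partial_x\arg w_j=\Im w_j-\Im w_{j+1}$, with indices modulo $m$. The function $\mathcal N$ is locally Lipschitz there. With $\epsilon_j=\operatorname{sgn}\Im w_j$, we get for almost every $x$
\[
\partial_x\mathcal N=\sum_j\epsilon_j(\Im w_j-\Im w_{j+1})=\sum_j|\Im w_j|-\sum_j\epsilon_{j-1}\Im w_j\geq0.
\]

\emph{Behavior at infinity.} Let $0<y<\pi$. The numbers $|\Im t_l|=|y+\pi(k-1-2l)|$ are distinct and smaller than $m\pi$. By \eqref{eq:luke}, as $x\to+\infty$ a single index $l$ dominates in all the $f_j$, namely the one with the largest $|\Im t_l|$ among those with $\gamma_l\neq0$. Then $w_j\sim\e^{t_l/m}$ for every $j$, and $\mathcal N\to|\Im t_l|$. By monotonicity,
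\begin{equation}\label{eq:angle}
\mathcal N(x+\ii y)\le(k-1)\pi+y\qquad\text{for all }x\in\R,
\end{equation}
for all but countably many $y\in(0,\pi)$.

\emph{Behavior at $t_*$.} For $0\le j<k$, we have $w_j(t)\sim-(d-j)/(t-t_*)$ as $t\to t_*$. If $t-t_*$ is small and has a small positive argument, then $k$ of the angles are close to $\pi$. As $k\pi>(k-1)\pi+\Im t_*$, this contradicts \eqref{eq:angle}.

By conjugation symmetry, no $\tau_k$ vanishes in $|\Im t|<\pi$. Each $\tau_k$ is real on $\R$, hence positive by \eqref{eq:plus}. For real $t$, the left side of \eqref{eq:toda} is therefore non-zero, so $\tau_k(t\pm\pi\ii)\ne0$. Dividing \eqref{eq:toda} by $2\pi\ii\,|\tau_k(t+\pi\ii)|^2$ gives \eqref{eq:toda2}.
\end{proof}

\begin{proposition}\label{prop:rep}
Suppose that $P$ in \eqref{eq:minus} is constant. Then $\Theta_k(y)=-\lambda+O(\e^{\epsilon y})$ as $y\to-\infty$, and for $|\Im t|<\pi$,
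\begin{equation}\label{eq:rep}
\log\tau_k(t)=\log P+\lambda t-\int_\R\frac{\Theta_k(y)+\lambda}{1+\e^{y-t}}\dd y.
\end{equation}
\end{proposition}
\begin{proof}
The function $h(z)=\log\tau_k(z)-\lambda z-\log P$ is analytic on the closed strip $|\Im z|\le\pi$. It is $O(\e^{\epsilon\Re z})$ at $-\infty$ and $O(\e^{\Re z/m})$ at $+\infty$. Moreover $h(y-\pi\ii)-h(y+\pi\ii)=2\pi\ii(\Theta_k(y)+\lambda)$. Integrate $h(z)/(1-\e^{z-t})$ over the boundary of the strip. The only pole is $z=t$, with residue $-h(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
By transposition we may assume that $n\ge N$. By \eqref{eq:Ftau} and Proposition \ref{prop:zeros}, $F$ is entire and has no zeros in the strip, and $\rho(x)=\Theta_N(-x)+\lambda_N$. Since $F(t)\to1$ as $t\to-\infty$, in \eqref{eq:minus} for $k=N$ we must have $\lambda=\lambda_N$ and $P$ constant. So $\rho$ decays exponentially at $+\infty$, and part 1 follows from \eqref{eq:toda2}. Formula \eqref{eq:rep} becomes
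\[
\log F(t)=-\int_\R\sigma_t(x)\rho(x)\dd x.
\]
This is the first identity in \eqref{eq:poisson}, by the exponential formula for Poisson processes. As $\rho(x)=O(\e^{-x/m})$ at $-\infty$, we can integrate by parts. This gives part 3, and differentiation then gives the second identity in \eqref{eq:poisson}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:OY}]
Fix $N$, drifts $a_k$ and a time $T>0$. Take $n=\lfloor TL\rfloor$ columns with $\alpha_j=L$, and let $L\to\infty$. The variable $\log d_{j,k}+\psi(L)$ has mean $a_k/L+O(L^{-2})$, variance $1/L+O(L^{-2})$, and fourth central moment $O(L^{-2})$. By the invariance principle, the partial sums along the rows converge to independent Brownian motions with drifts $a_k$. Since $\e^{-\psi(L)}\sim1/L$, the variable $\e^{n\psi(L)}Z$ is a Riemann sum which converges in law to the O'Connell-Yor partition function. If finitely many columns with fixed parameters are placed in front, the limit is the mixed partition function.

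Generalized gamma convolutions are closed under scaling and weak limits \cite[Theorem 3.1.5]{Bon}. So the Laplace transform of the limit is $\exp(-bs-\int\log(1+s\e^x)\,U(\mathrm dx))$ for some $b\geq 0$ and some measure $U\ge0$. Here $b=0$, because the limit takes arbitrarily small values with positive probability. Take $\rho(x)=U((x,\infty))$.
\end{proof}

\section{Logarithmic derivatives and a maximum principle}\label{sec:max}

In this section, $\vec c$ is generic, $\sum_jc_j=0$, and $|c_j|\le C_0$ for a fixed $C_0>0$. For $\kappa\in I_m=\{0,\frac1m,\dots,1\}$ and $r\in\R$, set
\[
u_m(\kappa,r)=\frac1m\Theta_{\kappa m}(mr),\qquad S_m(\kappa)=-\frac{\lambda_{\kappa m}}m,\qquad H(\kappa,r)=\frac{\e^r\sin\pi\kappa}\pi,\qquad B=2C_0+2.
\]
The sequence $S_m$ is concave, and $0\le S_m\le2C_0\kappa(1-\kappa)$. The function $u_m$ vanishes for $\kappa=0,1$, and it is increasing in $r$ for $0<\kappa<1$. By \eqref{eq:plus} and Proposition \ref{prop:rep},
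\begin{equation}\label{eq:ends}
\lim_{r\to-\infty}u_m=S_m,\qquad\lim_{r\to+\infty}(u_m-H)=\tfrac12\kappa(1-\kappa).
\end{equation}

Consider functions $f$ on $I_m\times\R$ which are $C^2$ in $r$ and $O(1+\e^r)$. For $0<\kappa<1$, define
\begin{align*}
\cA_mf(\kappa,r)={}&m^2\int_\R\frac{f(\kappa+\frac1m,r+\frac xm)+f(\kappa-\frac1m,r+\frac xm)-2f(\kappa,r)}{4\cosh^2(x/2)}\dd x\\
&+m^2\int_\R\frac{f(\kappa,r+\frac xm)+f(\kappa,r-\frac xm)-2f(\kappa,r)}{4\sinh^2(x/2)}\dd x,
\end{align*}
and, where $f_r>0$,
\[
\cS_mf=\frac{f_{rr}}{f_r}+\cA_mf.
\]

\begin{proposition}\label{prop:max}
For $0<\kappa<1$ we have $\cS_mu_m=0$. Consequently, if $u_m-f$ attains its maximum over $I_m\times\R$ at a point with $0<\kappa<1$, then $\cS_mf\geq0$ at that point. At such a minimum, $\cS_mf\le0$.
\end{proposition}
\begin{proof}
Let $g_k=-\tau_k'/\tau_k$ and $\ell(z)=1/(4\cosh^2(z/2))$. Differentiating \eqref{eq:rep} gives
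\begin{equation}\label{eq:g}
g_k(z)=\int_\R\Theta_k(y)\,\ell(z-y)\dd y,\qquad|\Im z|<\pi.
\end{equation}
For $|\eta|<\pi$, the function $x\mapsto\Re\ell(x+\ii\eta)$ is even and has integral $1$. Hence
\[
2\Re g_k(t+\ii\eta)-2\Theta_k(t)=\int_\R\big(\Theta_k(t+x)+\Theta_k(t-x)-2\Theta_k(t)\big)\Re\ell(x+\ii\eta)\dd x.
\]
We have $|\ell(x+\ii\eta)|\le1/(4\sinh^2(x/2))=-\ell(x+\pi\ii)$, so we can let $\eta\to\pi$ by dominated convergence. The logarithmic derivative of \eqref{eq:toda2} reads
\[
\frac{\Theta_k''(t)}{\Theta_k'(t)}+g_{k+1}(t)+g_{k-1}(t)-2\Re g_k(t+\pi\ii)=0.
\]
Substituting the two integral formulas and rescaling, we obtain $\cS_mu_m=0$.

At a maximum of $u_m-f$, we have $f_r=\partial_ru_m>0$ and $f_{rr}\geq\partial_r^2u_m$. Also $\cA_mf\geq\cA_mu_m$, because both kernels are positive. The case of a minimum is the same.
\end{proof}

For $|\lambda|<1$, we have the classical integrals
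\begin{equation}\label{eq:int}
\int_\R\frac{\e^{\lambda x}\dd x}{4\cosh^2(x/2)}=\frac{\pi\lambda}{\sin\pi\lambda},\qquad\int_\R\frac{\e^{\lambda x}+\e^{-\lambda x}-2}{4\sinh^2(x/2)}\dd x=2-2\pi\lambda\cot\pi\lambda.
\end{equation}
They give $\cA_mH=0$ and, for $0<\eta\le1$,
\[
\cA_m\e^{\eta r}=2\pi\eta m\tan\Big(\frac{\pi\eta}{2m}\Big)\e^{\eta r}\le4\pi\eta^2\e^{\eta r}.
\]
Moreover $\cA_m[\kappa(1-\kappa)]=-2$ and $\cA_mS_m\le0$. These formulas yield estimates that are uniform in $m$.

\begin{lemma}\label{lem:apriori}
\begin{enumerate}
\item $H\le u_m\le H+B\kappa(1-\kappa)$ on $I_m\times\R$.
\item For each $\epsilon>0$ there is $R$, depending only on $\epsilon$ and $C_0$, such that $S_m\le u_m\le S_m+\epsilon$ for $r\le-R$.
\end{enumerate}
\end{lemma}
\begin{proof}
The two inequalities in part 1 hold for $\kappa=0,1$, and by \eqref{eq:ends} they hold in the limits $r\to\pm\infty$. If one of them failed, the difference would attain an extremum with $0<\kappa<1$. This contradicts Proposition \ref{prop:max}, since $\cS_mH=1>0$ and $\cS_m[H+B\kappa(1-\kappa)]=1-2B<0$.

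In part 2, the lower bound follows from monotonicity in $r$. For the upper bound, choose $\eta\in(0,1)$ and then $R_0>0$ such that $\eta+\e^{-R_0}/\eta+4\pi\eta^2B<2\epsilon$. Put
\[
f=S_m+H+\epsilon\kappa(1-\kappa)+Q,\qquad Q=B\e^{\eta(r+R_0)}.
\]
We have $u_m\le f$ for $\kappa=0,1$ and in the limit $r\to-\infty$. By part 1, this also holds for $r\geq-R_0$. So if $u_m>f$ somewhere, then $u_m-f$ attains its maximum at a point with $0<\kappa<1$ and $r<-R_0$. At that point $Q<B$ and $H/Q\le\e^{-R_0}$, so that
\[
\cS_mf\le\frac{H+\eta^2Q}{H+\eta Q}+4\pi\eta^2Q-2\epsilon\le\eta+\frac{\e^{-R_0}}\eta+4\pi\eta^2B-2\epsilon<0.
\]
This contradicts Proposition \ref{prop:max}. Hence $u_m\le f$, and $f\le S_m+\epsilon$ for $r\le-R$ with $R$ large.
\end{proof}

\section{Solution of the limit equation}\label{sec:lim}

By \eqref{eq:int}, the two kernels in $\cA_m$ have second moments $\pi^2/3$ and $2\pi^2/3$. So the formal limit of $\cS_mu=0$ is
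\begin{equation}\label{eq:pde}
\Big(\pi^2+\frac1{u_r}\Big)u_{rr}+u_{\kappa\kappa}=0.
\end{equation}
A Legendre transform makes this equation linear, and $\omega$ is the relevant solution of the linear equation.

\subsection{The function $\omega$}

By dominated convergence, $\omega$ is continuous for $\nu\geq0$ and smooth for $\nu>0$. It satisfies
\begin{equation}\label{eq:sym}
\omega(q,0)=\min\{q,0\},\qquad\omega(-q,\nu)=\omega(q,\nu)-q,
\end{equation}
and for $\nu>0$,
\begin{equation}\label{eq:der}
\omega_q=\frac12-\frac1\pi\int_0^\infty\frac{q\dd y}{q^2+Y^2},\qquad\omega_\nu=\int_0^\infty\Big(\frac1{1+y}-\frac{Y\coth\pi y}{q^2+Y^2}\Big)\dd y.
\end{equation}
Let $\omega^0$ be defined by \eqref{eq:omega} with $Y$ replaced by $y+\pi\nu$. With $\zeta=q+\pi\ii\nu$, its derivatives are $\omega^0_q=\frac1\pi\arg\zeta$ and $\omega^0_\nu=\log|\zeta|$. Therefore $\omega^0=\frac1\pi\Im(\zeta\log\zeta-\zeta)$.

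\begin{lemma}\label{lem:omega}
Let $\nu>0$.
\begin{enumerate}
\item We have $\omega_{\nu\nu}+(\pi^2+1/\nu)\,\omega_{qq}=0$.
\item For $q\ge0$ and $j=0,1,\dots$, let $\xi_j>0$ solve $\xi-\frac1\pi\arctan(\pi\nu/\xi)=q+j$, and put $D_j=\nu+\pi^2\nu^2+\xi_j^2$. Then
\begin{equation}\label{eq:series}
\omega_q=\sum_{j\geq0}\frac\nu{D_j},\qquad\omega_\nu=\lim_{M\to\infty}\Big(\log M-\sum_{j<M}\frac{\xi_j}{D_j}\Big).
\end{equation}
\item We have $\omega_{qq}<0<\omega_{\nu\nu}$, and $\omega_q$ decreases from $1$ to $0$ as $q$ runs over $\R$. For $q\ne0$, as $\nu\downarrow0$, we have $\omega_q\to1_{q<0}$ and $\omega_\nu\downarrow\psi(|q|)$.
\item We have $\omega^0(q-1,\nu)\le\omega(q,\nu)\le\omega^0(q,\nu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $h=(Y^2-q^2)/(Y^2+q^2)^2$. Then $\omega_{qq}=-\frac1\pi\int_0^\infty h\dd y$ and $\omega_{\nu\nu}=\pi\int_0^\infty h\coth^2\pi y\dd y$. Since $Y\to\infty$ at both ends of $(0,\infty)$, we have $\int_0^\infty h\,Y_y\dd y=0$. Now insert $Y_y=1+\pi^2\nu-\pi^2\nu\coth^2\pi y$.

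2. View $Y$ as an odd meromorphic function of $y$. Its real part has the sign of $\Re y$, so the zeros of $Y+\ii q$ lie on the imaginary axis. In the upper half plane, they are the points $\ii x_j$ with $\pi\nu\cot\pi x_j=q+x_j$ and $j<x_j<j+\frac12$. Thus $q+x_j=\xi_j$ and $Y_y(\ii x_j)=D_j/\nu$.

Integrate $1/(Y+\ii q)$ and $\coth(\pi y)/(Y+\ii q)$ over the boundary of the upper half disc of radius $M-\frac12$. Both functions are regular at the poles of $\coth\pi y$. Their residues at $\ii x_j$ are $\nu/D_j$ and $-\ii\xi_j/(\pi D_j)$. On the arc, $\coth\pi y$ is bounded, and it tends to $1$ on the right half and to $-1$ on the left half. So the arc contributes $\pi\ii+o(1)$ to the first integral and $o(1)$ to the second. The diameter contributes
\[
-2\ii\int_0^{M-1/2}\frac{q\dd y}{q^2+Y^2}\qquad\text{and}\qquad2\int_0^{M-1/2}\frac{Y\coth\pi y}{q^2+Y^2}\dd y.
\]
Comparing with \eqref{eq:der} gives \eqref{eq:series}.

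3. We have $q+j<\xi_j<q+j+\frac12$ and $0<\partial_q\xi_j<1$. Termwise differentiation shows that $\omega_{qq}<0$ for $q\geq0$, and the series shows that $\omega_q\to0$ as $q\to+\infty$. For $q>0$ and $\nu\to0$, we have $\xi_j\to q+j$, and $|\xi_j/D_j-1/(q+j)|\le C(1+j)^{-2}$ uniformly in $\nu\le1$. This gives the two limits. Negative $q$ are covered by \eqref{eq:sym}, and $\omega_{\nu\nu}>0$ by part 1.

4. Since $y+\pi\nu\le Y\le(y+\pi\nu)\coth\pi y$, the integrand in
\[
\omega^0-\omega=\frac1{2\pi}\int_0^\infty\log\frac{q^2+Y^2}{q^2+(y+\pi\nu)^2}\dd y
\]
lies between $0$ and $2\log\coth\pi y$. Hence $\omega\le\omega^0$, and $\omega(q,\nu)-\omega^0(q-1,\nu)\to0$ as $q\to+\infty$. It remains to show that
\[
\omega_q(q,\nu)\le\omega^0_q(q-1,\nu)=\int_{q-1}^\infty\frac{\nu\dd x}{x^2+\pi^2\nu^2}.
\]
For $q\geq1$, this follows from \eqref{eq:series} and $D_j>(q+j)^2+\pi^2\nu^2$. For $0\le q\le1$, the number $\frac12$ separates the two sides. For $q\le0$, formula \eqref{eq:der} and $Y\geq y+\pi\nu$ give $\omega_q(q,\nu)\le\omega^0_q(q,\nu)\le\omega^0_q(q-1,\nu)$.
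\end{proof}

\subsection{The Legendre transform}

Let $\mu$ be a probability measure on $[-C_0,C_0]$ with mean zero. For $0<\kappa<1$, put
\begin{gather*}
\Omega(p,\nu)=\int\omega(p+c,\nu)\dd\mu(c),\qquad\Lambda(\kappa,\nu)=\inf_{p\in\R}\{p\kappa-\Omega(p,\nu)\},\\
u_\mu(\kappa,r)=\sup_{\nu\geq0}\{\nu r+\Lambda(\kappa,\nu)\},\qquad S_\mu(\kappa)=\Lambda(\kappa,0).
\end{gather*}
We set $u_\mu=S_\mu=0$ for $\kappa=0,1$. By \eqref{eq:sym}, the infimum defining $S_\mu$ is attained in $[-C_0,C_0]$, and $S_\mu\geq0$. If $\mu=\frac1m\sum_j\delta_{c_j}$, then $S_\mu=S_m$ on $I_m$. Since $\omega$ is $1$-Lipschitz in $q$,
\begin{equation}\label{eq:W1}
|u_\mu-u_{\tilde\mu}|\le W_1(\mu,\tilde\mu),\qquad|S_\mu-S_{\tilde\mu}|\le W_1(\mu,\tilde\mu),
\end{equation}
where $W_1$ is the Wasserstein distance.

\begin{proposition}\label{prop:sol}
\begin{enumerate}
\item $H\le u_\mu\le H+B\kappa(1-\kappa)$.
\item $u_\mu\geq S_\mu$, and $u_\mu\to S_\mu$ uniformly in $\kappa$ as $r\to-\infty$.
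\item Suppose that $\mu$ dominates a positive multiple of Lebesgue measure on $[-C_0,C_0]$. Then on $(0,1)\times\R$ the function $u_\mu$ is smooth, has $\partial_ru_\mu>0$, and solves \eqref{eq:pde}.
\end{enumerate}
\end{proposition}
\begin{proof}
1. The function $p\kappa+\nu r-\omega^0(p,\nu)$ is convex in $p$ and concave in $\nu$. It has a saddle point at $p+\pi\ii\nu=\e^{r+\pi\ii\kappa}$, with value $H(\kappa,r)$. By Jensen's inequality and Lemma \ref{lem:omega},
\[
\omega^0(p-C_0-1,\nu)\le\Omega(p,\nu)\le\omega^0(p,\nu).
\]
Hence $H\le u_\mu\le H+(C_0+1)\kappa$. By \eqref{eq:sym}, reflecting $\mu$ replaces $\kappa$ by $1-\kappa$. So we also have $u_\mu\le H+(C_0+1)(1-\kappa)$, and the claim follows.

2. The choice $\nu=0$ gives $u_\mu\ge S_\mu$. Let $\epsilon>0$. Since $\Omega$ is uniformly continuous on $[-C_0,C_0]\times[0,1]$, there is $\nu_0>0$ such that $\Lambda(\kappa,\nu)\le S_\mu(\kappa)+\epsilon$ for all $\kappa$ and all $\nu\le\nu_0$. For $\nu\geq\nu_0$ and $r<0$, part 1 gives $\nu r+\Lambda\le\nu_0r+u_\mu(\kappa,0)\le\nu_0r+1+B$. This is negative when $r$ is negative enough.

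3. Fix $\kappa\in(0,1)$. For $\nu>0$, the equation $\Omega_p=\kappa$ has a unique solution $p(\nu)$, which is smooth in $\nu$. We have
\[
\Lambda_\nu=-\Omega_\nu(p(\nu),\nu),\qquad\Lambda_{\nu\nu}=-\Omega_{\nu\nu}+\Omega_{p\nu}^2/\Omega_{pp}<0.
\]
Since $u_\mu$ is finite for every $r$, we have $\Lambda_\nu\to-\infty$ as $\nu\to\infty$. As $\nu\to0$, Lemma \ref{lem:omega} shows that $p(\nu)$ is bounded and that each of its limit points $p_*$ lies in $[-C_0,C_0]$. Along the corresponding subsequence, $\limsup\Omega_\nu(p(\nu),\nu)\le\Omega_\nu(p_*,\nu_0)$ for every $\nu_0>0$. By monotone convergence, $\Omega_\nu(p_*,\nu_0)\to-\infty$ as $\nu_0\downarrow0$, because $\psi(|q|)\sim-1/|q|$ is not integrable at $0$. Hence $\Lambda_\nu\to+\infty$ as $\nu\to0$.

It follows that $(p,\nu)\mapsto(\kappa,r)=(\Omega_p,\Omega_\nu)$ is a bijection from $\R\times(0,\infty)$ onto $(0,1)\times\R$. Its Jacobian $\Delta=\Omega_{pp}\Omega_{\nu\nu}-\Omega_{p\nu}^2$ is negative, and $u_\mu=p\kappa+\nu r-\Omega$ is the classical Legendre transform of $\Omega$. So $u_\mu$ is smooth, with
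\[
\partial_ru_\mu=\nu,\qquad\partial_r^2u_\mu=\Omega_{pp}/\Delta,\qquad\partial_\kappa^2u_\mu=\Omega_{\nu\nu}/\Delta.
\]
Now \eqref{eq:pde} follows from part 1 of Lemma \ref{lem:omega}.
\end{proof}

\section{Lower tail of the Log Gamma polymer partition function}\label{sec:ldp}

\paragraph{Convergence to the limit equation.}
\begin{proposition}\label{prop:conv}
Consider a sequence of vectors $\vec c$ as in Section \ref{sec:max}, with $m\to\infty$ and $\frac1m\sum_j\delta_{c_j}\to\mu$ weakly. If $\kappa_m\in I_m$ and $\kappa_m\to\kappa\in(0,1)$, then $u_m(\kappa_m,r)\to u_\mu(\kappa,r)$, locally uniformly in $r$.
\end{proposition}
\begin{proof}
Fix $\epsilon>0$. Mixing $\mu$ with a small multiple of the uniform law on $[-C_0,C_0]$, we obtain a measure $\tilde\mu$ as in part 3 of Proposition \ref{prop:sol}, with $W_1(\mu,\tilde\mu)\le\epsilon/2$. By \eqref{eq:W1}, $|S_m-S_{\tilde\mu}|\le\epsilon$ on $I_m$ for large $m$. Put
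\[
f^\pm(\kappa,r)=u_{\tilde\mu}(\kappa,r\pm\epsilon)\pm\epsilon\kappa(1-\kappa)\pm2\epsilon.
\]
We claim that for large $m$,
\begin{equation}\label{eq:sandwich}
f^-\le u_m\le f^+\qquad\text{on }I_m\times\R.
\end{equation}

We first localize. By part 1 of Lemma \ref{lem:apriori} and of Proposition \ref{prop:sol}, both $u_m-f^+$ and $f^--u_m$ are at most
\[
B\kappa(1-\kappa)-(1-\e^{-\epsilon})H-2\epsilon.
\]
This is negative if $\kappa$ is close to $0$ or $1$, or if $r$ is large. By part 2 of the same two statements, \eqref{eq:sandwich} also holds for $r\le-R$, with $R$ independent of $m$. So \eqref{eq:sandwich} can fail only inside a compact set $K\subset(0,1)\times\R$ that does not depend on $m$.

The functions $f^\pm$ are smooth near $K$, and they are $O(1+\e^r)$ everywhere. In the integrals defining $\cA_mf^\pm$, the range $|x|>\sqrt m$ contributes $o(1)$. On the remaining range we use Taylor's formula, in which the term linear in $x$ integrates to zero. This gives $\cA_mf^\pm\to f^\pm_{\kappa\kappa}+\pi^2f^\pm_{rr}$ uniformly on $K$. By \eqref{eq:pde}, it follows that
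\[
\cS_mf^\pm\to\mp2\epsilon\qquad\text{uniformly on }K.
\]
If $u_m>f^+$ somewhere, then $u_m-f^+$ attains its maximum in $K$, and $\cS_mf^+\geq0$ there by Proposition \ref{prop:max}. This is impossible for large $m$. The same argument excludes $u_m<f^-$, and \eqref{eq:sandwich} is proved.

Finally, $u_{\tilde\mu}$ is continuous and $|u_{\tilde\mu}-u_\mu|\le\epsilon/2$. The function $u_\mu(\kappa,\cdot)$ is finite and convex, hence continuous. Letting $m\to\infty$ and then $\epsilon\to0$ in \eqref{eq:sandwich} gives the result.
\end{proof}

\paragraph{The threshold.}
\begin{lemma}\label{lem:rc}
We have $\varphi(r)=0$ for $r\le r_c$, and $\varphi(r)>0$ for $r>r_c$.
\end{lemma}
\begin{proof}
Let $G(z,\nu)$ be the sum of the two integrals in the definition \eqref{eq:rate} of $\varphi$. It is concave in $z$ and convex in $\nu$. By \eqref{eq:sym}, $G(z,0)\le0$, with equality exactly for $z\in J$. Hence $\varphi\geq0$, and $G(z,\nu)/\nu$ decreases as $\nu\downarrow0$.

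By Lemma \ref{lem:omega}, $\omega(q,\nu)/\nu\downarrow\psi(q)$ for $q>0$. By monotonicity in $q$, this also holds for $q=0$. So the limit of $G(z,\nu)/\nu$ is the expression in braces in \eqref{eq:rc} if $z\in J$, and it is $-\infty$ otherwise. By concavity, for small $\nu$ the supremum of $G(\cdot,\nu)$ is attained in a fixed compact interval. For a decreasing family of continuous functions on a compact set, the maxima converge to the maximum of the limit. Thus $\sup_zG(z,\nu)/\nu\downarrow r_c$ as $\nu\downarrow0$, which implies the lemma.
\end{proof}

\paragraph{Proof of Theorem \ref{thm:ldp}.}
The function $\varphi$ is invariant under transposition and under a common shift of the parameters. Splitting the sequence in two if necessary, we may therefore assume that $n\geq N$ and $\sum_jc_j=0$. The empirical measure of $\vec c=(\vec a,\vec\alpha)$ converges to $\mu=\mu_a+\mu_\alpha$, and $S_m(N/m)\to-\int a\dd\mu_a(a)$. Using \eqref{eq:sym} and substituting $z=-p$, we see that
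\begin{equation}\label{eq:ident}
\varphi(r)=u_\mu(\kappa_0,r)+\int a\dd\mu_a(a).
\end{equation}
In particular $\varphi$ is finite and non-decreasing, and $\varphi(r)=H(\kappa_0,r)+O(1)$. Together with Lemma \ref{lem:rc}, this gives the stated properties of $\Phi$.

By Assumption \ref{ass}, there are $\gamma\in(0,1]$ and $C\geq1$ such that $\E[d_{j,k}^\gamma]\le C$ for all weights. Then $\E[Z^\gamma]\le(2C)^m$. By Markov's inequality, there is $A$ such that $\PP(Z\le\e^{Am})\geq\frac12$ for all $m$. Fix $r$, and take $r'\le\min\{-A,r_c,r\}$. Then
\begin{equation}\label{eq:base}
\frac1{2\e}\le F(mr')\le1.
\end{equation}

For fixed $m$, the numbers $F(mr)$ and $F(mr')$ are positive and continuous in the parameters. We can thus perturb the parameters by less than $1/m$ so that $\vec c$ becomes generic, keeps mean zero, and these two numbers change by a factor of at most $2$. For the perturbed parameters, \eqref{eq:Ftau} and \eqref{eq:g} give
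\[
\frac1{m^2}\log\frac{F(mr')}{F(mr)}=\int_{r'}^r\int_\R\Big(u_m\Big(\frac Nm,s+\frac xm\Big)-S_m\Big(\frac Nm\Big)\Big)\ell(x)\dd x\dd s.
\]
By Lemma \ref{lem:apriori}, $0\le u_m(\kappa,s)\le\e^s+B$, so dominated convergence applies. By Proposition \ref{prop:conv} and \eqref{eq:ident}, the right side tends to $\int_{r'}^r\varphi=\Phi(r)$. With \eqref{eq:base}, this proves that $m^{-2}\log F(mr)\to-\Phi(r)$ for the original parameters.

Finally, for every $\epsilon>0$,
\[
F\big(m(r+\epsilon)\big)-\exp(-\e^{\epsilon m})\le\PP(\log Z\le-mr)\le\e\,F(mr).
\]
Since $\Phi$ is finite and continuous, \eqref{eq:ldp} follows. \qed

\section{The homogeneous polymer and the conjectured rate function}\label{sec:hom}

In this section we prove Corollary \ref{cor:hom}.

\paragraph{The rate function.}
Here $m=2N$, $\mu_a=\frac12\delta_0$ and $\mu_\alpha=\frac12\delta_{2\theta}$. By concavity of $\omega$ in $q$, the infimum in \eqref{eq:rate} is attained at $z=\theta$. Hence
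\[
\varphi(r)=\sup_{\nu\geq0}\{\nu r-\omega(\theta,\nu)\},\qquad r_c=\psi(\theta).
\]
The function $\omega_\nu(\theta,\cdot)$ increases strictly from $\psi(\theta)$, and it is unbounded because $\varphi$ is finite. So for $r>\psi(\theta)$ we have $\varphi'(r)=\nu(r)$, where $\omega_\nu(\theta,\nu(r))=r$. By \eqref{eq:der}, this is equation \eqref{eq:nu}, and \eqref{eq:hom} follows.

Write $q_j=\theta+j$. As $\nu\to0$, the terms in \eqref{eq:series} satisfy $\xi_j/D_j=q_j^{-1}-2\nu q_j^{-3}+O(\nu^2q_j^{-3})$. Hence $\omega_\nu(\theta,\nu)=\psi(\theta)+|\psi''(\theta)|\nu+O(\nu^2)$, which gives the cubic behavior of $\Phi$.

\paragraph{The conjecture.}
For $0<s<-\theta\psi(\theta)$, Claeys and Mauersberger \cite{CM} define $b>0$ and $f(s)$ by
\begin{gather*}
\int_0^1\big(\theta\Re\psi(\theta+\ii x\theta b/2)+s\big)\frac{\mathrm dx}{\sqrt{1-x^2}}=0,\\
f(s)=\frac{b^2}\pi\int_0^1\big(\theta\Re\psi(\theta+\ii x\theta b/2)+s\big)\sqrt{1-x^2}\dd x.
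\end{gather*}
They conjecture that, for small $\theta$, the limit of $-N^{-2}\log\PP(\log Z\le2Ns/\theta)$ is $-\int_s^{-\theta\psi(\theta)}f$. Put
\[
s=-\theta r,\qquad\hat\nu(r)=\Big(\frac{\theta b}4\Big)^2,\qquad\hat\omega(\nu)=\frac1\pi\int_0^{2\sqrt\nu}\Re\psi(\theta+\ii y)\sqrt{4\nu-y^2}\dd y.
\]
Their two equations become $\hat\omega'(\hat\nu)=r$ and $-\theta f=4(\hat\nu r-\hat\omega(\hat\nu))$. Therefore the conjectured rate is given by the formula \eqref{eq:hom} for $4\Phi(r)$, with $\nu(r')$ replaced by $\hat\nu(r')$. The partial fraction expansion of $\psi$ gives
\begin{equation}\label{eq:hw}
\hat\omega'(\nu)=\frac2\pi\int_0^1\frac{\Re\psi(\theta+2\ii x\sqrt\nu)}{\sqrt{1-x^2}}\dd x=\lim_{M\to\infty}\Big(\log M-\sum_{j<M}\frac1{\sqrt{q_j^2+4\nu}}\Big).
\end{equation}

\paragraph{Comparison.}
We compare \eqref{eq:hw} with \eqref{eq:series} term by term. Let $\nu>0$, $T=\pi\nu/\xi_j$ and $x=\frac1\pi\arctan T$. Then $q_j=\xi_j-x$ and $D_j/\xi_j=\xi_j+(1+\pi^2\nu)T/\pi$. Expanding the squares and dropping positive terms, we find
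\[
\Big(\frac{D_j}{\xi_j}\Big)^2-(q_j^2+4\nu)\geq\Big(\frac{T^2}{\pi^2}-x^2\Big)+2\nu\Big(T^2+\frac{\arctan T}T-1\Big)>0,
\]
because $T-T^3/3<\arctan T<T$. Hence $\omega_\nu(\theta,\nu)>\hat\omega'(\nu)$ for all $\nu>0$. Both functions are increasing, so $\nu(r)<\hat\nu(r)$ for all $r>\psi(\theta)$. By \eqref{eq:hom}, the true rate function is strictly smaller than the conjectured one. \qed

\begin{thebibliography}{99}\small

\bibitem{BS} G. Barles and P. E. Souganidis, Convergence of approximation schemes for fully nonlinear second order equations, \emph{Asymptotic Anal.} 4 (1991).

\bibitem{BCD} G. Barraquand, I. Corwin, and E. Dimitrov, Fluctuations of the log-gamma polymer free energy with general parameters and slopes, arXiv:2012.12316.

\bibitem{Bon} L. Bondesson, \emph{Generalized Gamma Convolutions and Related Classes of Distributions and Densities}, Lecture Notes in Statistics 76, Springer, 1992.

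\bibitem{BCFV} A. Borodin, I. Corwin, P. Ferrari, and B. Vet\H{o}, Height fluctuations for the stationary KPZ equation, \emph{Math. Phys. Anal. Geom.} 18 (2015).

\bibitem{BCR} A. Borodin, I. Corwin, and D. Remenik, Log-Gamma polymer free energy fluctuations via a Fredholm determinant identity, \emph{Comm. Math. Phys.} 324 (2013), arXiv:1206.4573.

\bibitem{CC} M. Cafasso and T. Claeys, Biorthogonal measures, polymer partition functions, and random matrices, arXiv:2401.10130.

\bibitem{CC2} M. Cafasso and T. Claeys, A Riemann-Hilbert approach to the lower tail of the Kardar-Parisi-Zhang equation, \emph{Comm. Pure Appl. Math.} 75 (2022).

\bibitem{CMR} M. Cafasso, M. Mucciconi, and G. Ruzza, Multiplicative averages of Plancherel random partitions: elliptic functions, phase transitions, and applications, arXiv:2601.05164.

\bibitem{CM} T. Claeys and J. Mauersberger, Large deviations for the log-Gamma polymer, arXiv:2410.18818.

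\bibitem{CW} T. Claeys and D. Wang, Random matrices with equispaced external source, \emph{Comm. Math. Phys.} 328 (2014).

\bibitem{COSZ} I. Corwin, N. O'Connell, T. Sepp\"al\"ainen, and N. Zygouras, Tropical combinatorics and Whittaker functions, \emph{Duke Math. J.} 163 (2014).

\bibitem{DLM1} S. Das, Y. Liao, and M. Mucciconi, Large deviations for the $q$-deformed polynuclear growth, arXiv:2307.01179.

\bibitem{DLM2} S. Das, Y. Liao, and M. Mucciconi, Lower tail large deviations of the stochastic six vertex model, preprint, 2024.

\bibitem{DDT} P. Dorey, C. Dunning, and R. Tateo, Differential equations for general $SU(n)$ Bethe ansatz systems, \emph{J. Phys. A} 33 (2000).

\bibitem{GGI} S. Galkin, V. Golyshev, and H. Iritani, Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures, \emph{Duke Math. J.} 165 (2016).

\bibitem{GS} N. Georgiou and T. Sepp\"al\"ainen, Large deviation rate functions for the partition function in a log-gamma distributed random potential, \emph{Ann. Probab.} 41 (2013).

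\bibitem{IMS} T. Imamura, M. Mucciconi, and T. Sasamoto, Solvable models in the KPZ class: approach through periodic and free boundary Schur measures, arXiv:2204.08420.

\bibitem{LD} P. Le Doussal, Large deviations for the Kardar-Parisi-Zhang equation from the Kadomtsev-Petviashvili equation, \emph{J. Stat. Mech.} (2020).

\bibitem{Luke} Y. L. Luke, \emph{The Special Functions and Their Approximations}, Vol. I, Academic Press, 1969.

\bibitem{MPS} J. Mallet-Paret and H. L. Smith, The Poincar\'e-Bendixson theorem for monotone cyclic feedback systems, \emph{J. Dynam. Differential Equations} 2 (1990).

\bibitem{OY} N. O'Connell and M. Yor, Brownian analogues of Burke's theorem, \emph{Stochastic Process. Appl.} 96 (2001).

\bibitem{Sep} T. Sepp\"al\"ainen, Scaling for a one-dimensional directed polymer with boundary conditions, \emph{Ann. Probab.} 40 (2012).

\bibitem{Tsai} L.-C. Tsai, Exact lower-tail large deviations of the KPZ equation, \emph{Duke Math. J.} 171 (2022).

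\end{thebibliography}

\end{document}
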